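# Rigidity of hyperbolic manifolds with geodesic boundary: cusps and a global theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kerckhoff and Storm proved that compact hyperbolic $n$-manifolds with totally geodesic boundary are infinitesimally rigid for $n\ge4$. We prove their conjecture that finite volume suffices for $n\ge5$, and their conjecture on the deformations that occur for $n=4$. We then prove a Mostow rigidity theorem in infinite volume. If $n\ge 4$, $W$ is compact, and $\partial W$ has a collar of width at least $C_n\log(2+\operatorname{vol}\partial W)$, then every discrete faithful representation of $\pi_1W$ in $\operatorname{Isom}(\mathbb H^n)$ is conjugate to the holonomy.

## 1. Introduction

Fix $n\ge4$. Put $\mathbb H=\mathbb H^n$, $S=\partial\mathbb H$ and $G=\operatorname{Isom}(\mathbb H)$, with Lie algebra $\mathfrak g$. Let $W$ be a connected, complete, finite-volume hyperbolic $n$-manifold with nonempty totally geodesic boundary $M$. Identify $\Gamma=\pi_1W$ with its holonomy image in $G$. The infinite-volume manifold $X=\mathbb H/\Gamma$ has convex core $W$.

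Let $\mathcal E$ be the local system of germs of Killing fields. The manifold $W$ is *infinitesimally rigid* if $H^1(W;\mathcal E)=H^1(\Gamma;\mathfrak g)$ vanishes. This implies local rigidity [We]. Along $M$ we have $\mathcal E=\mathcal H\oplus\mathcal S$, the $+1$ and $-1$ eigenspaces of the reflection in $M$. The summand $\mathcal H$ is the local system of Killing fields of $M$.

### Known results

Kerckhoff and Storm [KS1] proved that $W$ is infinitesimally rigid when it is compact. They also explained how to extend this to the case where only $M$ is compact. Rigidity can fail when $n=4$ and $M$ is noncompact [KS2]. They left three problems [KS1, §6].

1. *Conjecture.* If $n\ge5$, every $W$ is infinitesimally rigid.
2. *Conjecture.* If $n=4$, a nontrivial deformation of $W$ restricts nontrivially to both $H^1(M;\mathcal H)$ and $H^1(M;\mathcal S)$.
3. *Question.* If $W$ is compact, is every homotopy equivalence from $X$ to a complete hyperbolic $n$-manifold homotopic to an isometry?

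I know of no later solution to any of these. Global rigidity is known when the second manifold is also assumed to have a finite-volume core with geodesic boundary (Frigerio [Fr]). Storm [St] showed that compact cores with geodesic boundary uniquely minimize volume. In dimension three, where $X$ is flexible, Kent and Minsky [KM] showed that a wide collar forces the skinning map to have small diameter, with constants depending on the genus and injectivity radius of the boundary.

### New results

**Theorem A.** *For every $n\ge4$, each of the restriction maps*
$$H^1(W;\mathcal E)\to H^1(M;\mathcal H),\qquad H^1(W;\mathcal E)\to H^1(M;\mathcal S)$$
*is injective. If $n\ge5$, or if $M$ is compact, then $W$ is infinitesimally rigid.*

This proves both conjectures and contains the main theorem of [KS1].

The *collar width* $w$ of a compact $W$ is half the length of the shortest geodesic arc meeting $M$ orthogonally at both ends.

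**Theorem B.** *For every $n\ge4$ there is a constant $C_n$ with the following property. If $W$ is compact and*
$$w\ \ge\ C_n\log(2+\operatorname{vol}M),$$
*then every discrete faithful representation $\rho:\Gamma\to G$ is conjugate to the inclusion. Equivalently, every homotopy equivalence from $X$ to a complete hyperbolic $n$-manifold is homotopic to an isometry.*

The representation $\rho$ is not assumed to be near the inclusion, or geometrically finite, or to preserve any hyperplane on the boundary subgroups. There is no hypothesis on injectivity radius. Theorem B answers the third problem for wide collars. I do not settle it for narrow collars.

**Corollary C.** *Let $N$ be a closed hyperbolic $n$-manifold, $n\ge4$, and let $\Sigma\subset N$ be a closed, connected, embedded, two-sided totally geodesic hypersurface. Then $\Sigma$ lifts to a finite cover of $N$ such that each component obtained by cutting along this lift satisfies the conclusion of Theorem B.*

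This applies in particular when $\Sigma$ itself contains a totally geodesic hypersurface [GT]. In that case the boundary group can be bent in $G$.

### Method and quoted theorems

Theorem A has a short proof by doubling with a sign.

For Theorem B we use the barycenter maps of Douady–Earle and Besson–Courtois–Gallot [BCG]. We map $X$ to $\mathbb H/\rho(\Gamma)$ and back, and show that the Jacobian defect of the composite decays exponentially across the collar (§4). Stability in Liouville's theorem then gives new boundary maps with at most half the defect (§5). Iterating forces $\rho$ to be conjugate to the inclusion. The idea of exploiting a wide collar comes from [KM].

We use the following results.

**(Q1)** [We, GR] We have $H^1(N;\mathcal E)=0$ if $N$ is a closed hyperbolic manifold of dimension at least $3$, or a complete finite-volume one of dimension at least $4$.

**(Q2)** [BCG, Appendix B] Let $A\ge0$ be a symmetric $n\times n$ matrix with trace $1$ and $I-A>0$. Then
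$$J(A):=\Big(\frac{n-1}{\sqrt n}\Big)^n\frac{\sqrt{\det A}}{\det(I-A)}\le1,$$
with equality only for $A=I/n$.

**(Q3)** [Zi, 4.3.7 and 4.3.9] If a discrete subgroup of $G$ acts continuously on a compact metric space $Z$, there is a measurable, almost everywhere equivariant map $S\to\operatorname{Prob}(Z)$.

**(Q4)** (Reshetnyak [Re]) Let $m\ge3$. There are $\varepsilon_m,C_m'>0$ with the following property. If $\varepsilon\le\varepsilon_m$ and $f$ is a nonconstant $(1+\varepsilon)$-quasiregular map from the unit ball of $\mathbb R^m$ to $\mathbb R^m$, then some Möbius map $g$ satisfies $|g^{-1}f(x)-x|\le C_m'\varepsilon$ on the ball.

## 2. Proof of Theorem A

Let $N=W\cup\sigma W$ be the double of $W$, with its reflection $\sigma$. It is complete and has finite volume, so $H^1(N;\mathcal E)=0$ by (Q1).

Let $a\in H^1(W;\mathcal E)$ restrict to $(a_{\mathcal H},a_{\mathcal S})$ on $M$. Then $\sigma a\in H^1(\sigma W;\mathcal E)$ restricts to $(a_{\mathcal H},-a_{\mathcal S})$. If $a_{\mathcal S}=0$, the classes $a$ and $\sigma a$ agree on $M$. If $a_{\mathcal H}=0$, the classes $a$ and $-\sigma a$ agree on $M$. In either case Mayer–Vietoris shows that $a$ extends to $N$, so $a=0$. This proves both injectivity statements.

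Next, $M$ has finite volume. To see this, choose a $\sigma$-invariant family of disjoint horospherical cusp neighborhoods in $N$. Its complement is compact. If $M$ meets a cusp $E\times[0,\infty)$, then $\sigma$ acts on that cusp by an isometry of the closed flat manifold $E$. The intersection with $M$ is $E^\sigma\times[0,\infty)$, which has finite volume.

Thus (Q1) gives $H^1(M;\mathcal H)=0$ if $n\ge5$ or if $M$ is compact. In these cases $H^1(W;\mathcal E)=0$. ∎

## 3. Natural maps

From now on $W$ is compact and $\rho$ is discrete and faithful. Put $m=n-1$ and $V=\operatorname{vol}M$, and write $\mathsf g$ for the hyperbolic metric. The positive constants $c,C$, and those implicit in $O(\cdot)$, **depend only on $n$**. They may change from line to line.

We may assume that $W$ is oriented. Indeed, the orientation cover has the same collar width and twice the boundary volume. If $\rho$ is the identity on a finite-index normal subgroup, then each $\gamma^{-1}\rho(\gamma)$ centralizes that subgroup. It therefore fixes the limit set pointwise, and so is trivial.

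For $x\in\mathbb H$ and $\xi\in S$, let $v_x(\xi)$ be the unit vector at $x$ pointing to $\xi$. Let $\nu_x$ be the visual probability measure, and put $d_x(\xi,\eta)=|v_x(\xi)-v_x(\eta)|$. Recall that
$$d_y\le e^{d(x,y)}d_x,\qquad \nabla v=-(I-v\otimes v),\qquad \nabla_x\log\frac{d\nu_x}{d\nu_o}=m\,v_x. \tag{1}$$

A *kernel* is a measurable map $\phi:S\to\operatorname{Prob}(S)$ for which the measures $\mu_x=\int\phi_\xi\,d\nu_x(\xi)$ have no atoms. A homeomorphism of $S$ defines a kernel by Dirac masses. We write $\mathbb E_x$ for integration against $d\phi_\xi(\eta)\,d\nu_x(\xi)$.

**Lemma 1.** *Every isomorphism $\theta:\Gamma_1\to\Gamma_2$ between torsion-free discrete subgroups of $G$ admits an equivariant kernel.*

*Proof.* Take an equivariant map $\phi$ from (Q3). The set $Z$ of atoms of $\mu_o$ is countable and invariant. The stabilizer in $\Gamma_2$ of a point of $Z$ is virtually abelian. Its preimage in $\Gamma_1$ therefore acts freely and properly on $S$ minus at most two points.

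It follows that the diagonal action on $S\times Z$ has a Borel fundamental domain, up to null sets. Let $\lambda(\xi,\eta)=\nu_o$ on this domain, and extend equivariantly. Then
$$\xi\longmapsto\phi_\xi|_{S\setminus Z}+\sum_{\eta\in Z}\phi_\xi(\{\eta\})\,\lambda(\xi,\eta)$$
is an equivariant kernel. ∎

The *natural map* of a kernel sends $x$ to the barycenter $F(x)$ of $\mu_x$. This is the unique point with $\mathbb E_x\,v_{F(x)}(\eta)=0$ (see [BCG]). The map $F$ is smooth by the implicit function theorem, and it inherits the equivariance of $\phi$. Put
$$\delta_F=1-|\operatorname{Jac}F|,\qquad h_F=F^*\mathsf g-\mathsf g.$$
We say that $g\in G$ *$\varepsilon$-approximates $\phi$ at $x$* if $\mathbb E_x\,d_x(\xi,g^{-1}\eta)^2\le\varepsilon^2$.

**Lemma 2.**

(a) *We have $\delta_F\ge0$ and $\|\Lambda^{n-1}dF\|\le C$.*

(b) *At each $x$, some $g\in G$ $\,C\sqrt{\delta_F(x)}$-approximates $\phi$.*

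(c) *Suppose that $g$ $\varepsilon$-approximates $\phi$ at $x$, with $\varepsilon\le c$. Then on $B(x,2)$ the map $g^{-1}F$ is $C\varepsilon$-close to the identity in $C^2$, and*
$$|h_F|+|\nabla h_F|\le C\varepsilon,\qquad |\operatorname{tr}h_F|+|\operatorname{div}h_F|+\delta_F\le C\varepsilon^2 .$$

*Proof.* (a) Put $u=v_x(\xi)$, $u'=v_{F(x)}(\eta)$, $A=\mathbb E_x[u'u'^T]$ and $Q=\mathbb E_x[u'u^T]$. Differentiating the barycenter equation with (1) gives $(I-A)\,dF=mQ$. Since $\mathbb E_x[uu^T]=I/n$,
$$A-nQQ^T=\mathbb E_x\big[(u'-nQu)(u'-nQu)^T\big]\ge0. \tag{2}$$
Let $a_1\ge\dots\ge a_n$ be the eigenvalues of $A$. By (2), the $i$-th singular value of $dF$ is at most $\frac m{\sqrt n}\frac{\sqrt{a_i}}{1-a_i}$. Hence $|\operatorname{Jac}F|\le J(A)\le1$.

For $i\ge2$ we have $a_i\le\min(\frac12,1-a_1)$. The product of the first $k$ of these bounds is therefore at most $C(1-a_1)^{(k-3)/2}$. Taking $k=n-1\ge3$ proves (a).

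(b) Taking $k=n$ shows that $J(A)\to0$ as $a_1\to1$. The function $\frac12\log a-\log(1-a)$ has negative second derivative at $1/n$. With (Q2) and compactness, these two facts give $J(A)\le1-c\|A-I/n\|^2$.

We may assume that $\delta=\delta_F(x)$ is small. Then $A=I/n+O(\sqrt\delta)$. Also
$$1-\delta=J(A)\sqrt{\det(nQQ^T)/\det A}.$$
So every eigenvalue of $A^{-1/2}nQQ^TA^{-1/2}$ lies in $[(1-\delta)^2,1]$. By (2), $\mathbb E_x|u'-nQu|^2\le2\delta$. Moreover $(nQ)(nQ)^T=I+O(\sqrt\delta)$, so $nQ$ is within $C\sqrt\delta$ of a linear isometry $T_x\mathbb H\to T_{F(x)}\mathbb H$. Take $g$ with this differential.

(c) Use the ball model, and normalize so that $x=0$ and $g=1$. Put $P(z,\xi)=d\nu_z/d\nu_0$. Then $y=F(z)$ is the unique solution of
$$\Psi(z,y):=\mathbb E_0\big[P(z,\xi)\,v_y(\eta)\big]=0 .$$
Let $\zeta$ be the projection of $\eta-\xi$ to $T_\xi S$. Taylor expansion in $\eta$ gives $\Psi=\Psi_0+\Psi_1+O(\varepsilon^2)$, where
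$$\Psi_0=\int v_y\,d\nu_z,\qquad \Psi_1=\mathbb E_0\big[P(z,\xi)\,(D_\xi v_y)\zeta\big]=O(\varepsilon).$$
These estimates hold in $C^4$ on $B(0,3)\times B(0,3)$. On the diagonal, $\Psi_0=0$ and $\partial_y\Psi_0=-\frac mnI$. The implicit function theorem gives $F(z)=z+O(\varepsilon)$ in $C^2$ on $B(0,2)$. Substituting this into $\Psi=0$ gives
$$F(z)=z+Z(z)+O(\varepsilon^2)\ \text{ in }C^2,\qquad Z(z)=\tfrac nm\Psi_1(z,z).$$
Thus $h_F=\mathcal L_Z\mathsf g+O(\varepsilon^2)$ in $C^1$.

The field $Z$ is a visual extension in the sense of Ahlfors and Thurston. It is an average of the fields $z\mapsto P(z,\xi)(D_\xi v_z)\zeta$. In upper half-space coordinates $(x_1,\dots,x_m,r)$ with $\xi=\infty$, such a field is, after a rotation, a constant multiple of $r^{n+1}\partial_1$. This is because $P$ is proportional to $r^m$ and $(D_\xi v_z)\zeta$ is proportional to $r^2\partial_1$. Now
$$\mathcal L_{r^{n+1}\partial_1}\mathsf g=(n+1)\,r^{n-2}(dx_1\otimes dr+dr\otimes dx_1)$$
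is traceless. It is also divergence-free, since $\operatorname{div}h=r^n\operatorname{div}_{\rm Eucl}(r^{2-n}h)$ for traceless symmetric $h$.

So $\operatorname{tr}h_F$ and $\operatorname{div}h_F$ are $O(\varepsilon^2)$. Finally, $|\operatorname{Jac}F|=\sqrt{\det(I+h_F)}=1+O(\varepsilon^2)$. ∎

A *pair* consists of a $\rho$-equivariant kernel and a $\rho^{-1}$-equivariant kernel. Pairs exist by Lemma 1. Let $F,F'$ be the two natural maps, and put
$$H=F'\circ F,\qquad \delta=1-|\operatorname{Jac}H| .$$
Then $H$ descends to a self-map of $X$ which is homotopic to the identity along geodesics. We have
$$\max(\delta_F,\ \delta_{F'}\circ F)\le\delta\le\delta_F+\delta_{F'}\circ F. \tag{3}$$

**Lemma 3.** *If $d(x,y)\le1$, then $\delta(y)\le C\delta(x)$. There is a smooth symmetric $2$-tensor $k$ on $X$ such that, for every unit vector $e$,*
$$|\operatorname{tr}k|+|\operatorname{div}k|\le C\delta,\qquad |\operatorname{Jac}(dH|_{e^\perp})|=1-\tfrac12k(e,e)+O(\delta).$$

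*Proof.* Let $c_0$ be a small constant and suppose $\delta(x)<c_0$. By (3), Lemma 2(b),(c) applies to $F$ at $x$ and to $F'$ at $F(x)$, with $\varepsilon=C\sqrt{\delta(x)}$. Since $F(B(x,1))\subset B(F(x),2)$, the first assertion follows at $x$. It is trivial where $\delta(x)\ge c_0$.

Put $h=H^*\mathsf g-\mathsf g=h_F+F^*h_{F'}$. Near $x$, the tensor $F^*h_{F'}$ is $O(\varepsilon)$ in $C^1$. Its trace and divergence for the metric $\mathsf g+h_F$ are $O(\varepsilon^2)$. Replacing that metric by $\mathsf g$ changes them by $O(\varepsilon^2)$. Hence on $\{\delta<c_0\}$,
$$|h|+|\nabla h|\le C\sqrt\delta,\qquad|\operatorname{tr}h|+|\operatorname{div}h|\le C\delta .$$
On this set $\delta=1-\sqrt{\det(I+h)}$ is smooth, with $|\nabla\delta|\le C$.

Let $k=\chi(\delta)h$, where $\chi$ is a fixed cutoff equal to $1$ on $[0,c_0/2]$ and supported in $[0,c_0)$. The first estimate follows. Where $\delta\le c_0/2$, the second follows by expanding $\sqrt{\det(I+h|_{e^\perp})}$. Elsewhere it follows from Lemma 2(a). ∎

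## 4. Decay across the collar

Let $\tau$ be the signed distance to $M$ in $X$, positive in $W$. For $0\le t<w$ put
$$M_t=\{\tau=t\},\qquad W_t=\{\tau\ge t\},\qquad D(t)=\int_{M_t}\delta,\qquad \Phi(t)=\int_{W_t}\delta .$$
Thus $\Phi'=-D$. Counting area with multiplicity, put
$$\mathcal A(t)=\operatorname{Area}(H|_{M_t})-\operatorname{Area}(M_t).$$
We say that a pair has *size at most $s$* if $\sup_X\delta\le s$ and $\mathcal A(0)\le sV$. By Lemma 2(a), **every pair has size at most a constant $s_0=s_0(n)$**.

**Lemma 4.** *For $0<t<w$ we have $m\tanh t\cdot\Phi(t)\le\mathcal A(t)$.*

*Proof.* Give $Y=M\times\mathbb R$ the metric $dr^2+\cosh^2r\,\mathsf g_M$. The normal exponential map $p:Y\to X$ is a local isometry, and it identifies $M\times(-\infty,w)$ with $\{\tau<w\}$. For a function $q$ on $X$, define the $m$-form
$$\beta=\Big(1+\int_0^r q(p(z,r'))\cosh^m r'\,dr'\Big)\operatorname{vol}_M$$
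on $Y$. If $q$ is smooth, then $d\beta=p^*(q\operatorname{vol})$.

Restrict the homotopy from the identity to $H$ to $M_t$, and lift it to $Y$. It ends at a map $\tilde H:M_t\to Y$. We claim that
$$\int_{W_t}\big(q\operatorname{vol}-H^*(q\operatorname{vol})\big)=\int_{M_t}(\tilde H^*\beta-\beta). \tag{4}$$
Let $\mathcal K$ be the chain homotopy operator on forms. The outward normal of $W_t$ is $-\partial_r$, so by Stokes' theorem the left side is $\int_{M_t}\mathcal K(q\operatorname{vol})$. Upstairs, the integrand is $\mathcal K\,d\beta=\tilde H^*\beta-\beta-d\mathcal K\beta$. This proves (4). By locally uniform approximation, (4) also holds for continuous $q$.

Take $q=m\tanh\big(\min(\max(\tau,0),t)\big)$. Then $0\le q\le m\tanh t$, and $q=m\tanh t$ on $W_t$. So the left side of (4) is at least $m\tanh t\cdot\Phi(t)$.

For $r\le0$ we have $q\circ p=0$. For $r\ge0$ we have $\tau\circ p\le r$, so $0\le q\circ p\le m\tanh r$, with equality on the right when $r\le t$. The coefficient of $\beta$ therefore lies between $1$ and $\cosh^mr$, and it equals $\cosh^mt$ on $M_t$. Hence $|\beta|\le1$ on $Y$, and $\beta$ restricts to the area form on $M_t$. So the right side of (4) is at most $\mathcal A(t)$. ∎

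**Proposition 5.** *For a pair of size at most $s$, we have $\Phi(t)\le Ce^{-ct}Vs$ for $1\le t<w$.*

*Proof.* Put $a(t)=-\int_{M_t}k(\nabla\tau,\nabla\tau)$. Lemma 3 gives
$$\mathcal A=\tfrac12a+O(D). \tag{5}$$
In particular $a(0)\le CVs$. In the collar, $\operatorname{Hess}\tau=\tanh\tau\,(\mathsf g-d\tau^2)$. Hence
$$\operatorname{div}\big(k(\nabla\tau,\cdot)\big)=-\tanh\tau\;k(\nabla\tau,\nabla\tau)+O(\delta).$$
The divergence theorem gives $a'+a\tanh t=O(D)$. Multiplying by $\cosh t$ and integrating, we obtain
$$a(t)\le Cb(t),\qquad\text{where } b(t)=e^{-t}\Big(Vs+\int_0^te^rD(r)\,dr\Big).$$
By Lemma 4 and (5), $\Phi\le C(b+D)$ for $t\ge1$.

Put $L=b+2\Phi$. Then $L\le C(b+D)$ for $t\ge1$. Since $b'=-b+D$,
$$L'=-(b+D)\le-cL .$$
Finally, $D\le CVs$ on $[0,1]$, so $L(1)\le CVs$. ∎

## 5. Improving a pair

We first isolate the region where Proposition 5 gives no pointwise control. For each boundary hyperplane $P$ of $\widetilde W\subset\mathbb H$, let $P^-$ be the closed half-space that it bounds on the side away from $\widetilde W$. These half-spaces are pairwise at distance at least $2w$.

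**Lemma 6.** *Suppose $w\ge C$. There is a $\Gamma$-invariant family of closed convex subsets of $\mathbb H$, called holes, with the following properties.*

1. *Distinct holes are at distance greater than $2$.*
2. *Each $P^-$ lies in a hole $K$ with $\partial_\infty K=\partial_\infty P^-$. Every other hole has exactly two ideal points.*
3. *Let $U$ be the closure of the complement of the holes. On $U$ we have $\tau\ge w/2$, and the injectivity radius of $X$ is at least $c$.*

*Proof.* Let $\mu\le1$ be a Margulis constant. For an axis $\ell$ of $\Gamma$, let $T_\ell(r)$ be the set of points moved at most $r$ by some nontrivial element with axis $\ell$. The sets $T_\ell(\mu)$ are pairwise disjoint. A nonempty $T_\ell(r)$ is a union of convex sets containing $\ell$, and it lies within bounded distance of $\ell$. Only finitely many orbits of axes have $T_\ell(\mu)\neq\emptyset$.

Given $R>1$, there is $\mu'=\mu'(n,R)>0$ such that the $R$-neighborhood of $T_\ell(\mu')$ lies in $T_\ell(\mu)$. Indeed, by compactness of $O(n)$, an isometry that moves $x$ sufficiently little has a bounded positive power moving every point of $B(x,R)$ by at most $\mu$.

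Assume $w\ge R$, and let $N_P$ be the closed $w/2$-neighborhood of $P^-$. If $T_\ell(\mu')$ comes within $R$ of $N_P$, then a nontrivial element with axis $\ell$ moves a point of $N_P$ by at most $\mu<w$. That element preserves $P$, so $\ell\subset P$. Consequently the sets
$$N_P\cup\bigcup_{\ell\subset P}T_\ell(\mu'),\qquad\qquad T_\ell(\mu')\neq\emptyset\quad(\ell\text{ in no }P)$$
are pairwise at distance at least $R$.

Any two points of one of these sets are joined inside it by three geodesic segments. So the set is uniformly quasiconvex, and its closed convex hull lies within a distance $R_0(n)$ of it. Take $R=2R_0+3$, and let the holes be these hulls. ∎

Each point of $U$ is the center of an embedded ball of radius $c$ in $W_{w/2-1}$. So Lemma 3 and Proposition 5 give, for a pair of size at most $s$,
$$\delta_F\le\delta\le Ce^{-cw}Vs\quad\text{on }U. \tag{6}$$

To fill the holes we use the following notion. For $g\in G$ put $|g|_x=\sup_\xi d_x(g\xi,\xi)$. This is symmetric and subadditive, and $|g|_y\le e^{d(x,y)}|g|_x$. An *$\varepsilon$-field* on a $\Gamma$-invariant subset of $\mathbb H$ is a map $x\mapsto g_x\in G$, not necessarily continuous, such that
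$$g_{\gamma x}=\rho(\gamma)g_x\gamma^{-1},\qquad |g_x^{-1}g_y|_x\le\varepsilon\quad\text{when }d(x,y)\le1 .$$

The group $G$ acts smoothly, freely and properly on the $(n+1)$-tuples in $S$ that lie on no round hypersphere. This gives two elementary facts.

**(M1)** When either is small, $|g|_x$ is comparable to $\|g-I\|$, computed in a Lorentz orthonormal basis whose timelike vector is $x$.

**(M2)** Let $f$ be any map from a $d_x$-ball of radius $1/16$ to $S$. If $g_1^{-1}f$ and $g_2^{-1}f$ both move points by at most $\varepsilon$, then $|g_1^{-1}g_2|_x\le C\varepsilon$.

We also need (Q4) for a sphere-valued quasiregular map $f$ defined near a closed ball $\bar B$. It suffices to show that $f(B)\ne S$. Consider the set of $r\in(0,1]$ with $f(rB)\neq S$. It is nonempty. It is closed because $f$ is an open map and $S$ is compact. It is open because, for such $r$, (Q4) applies on $rB$ and shows that $f(r\bar B)$ misses an open set. Hence it contains $1$.

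**Proposition 7.** *If $\delta_F\le\varepsilon^2$ on $U$ and $\varepsilon\le c$, there is a $C\varepsilon$-field on $\mathbb H$.*

*Proof. Step 1: near $U$.* Let $g^0_y$ be the isometry that takes $y$ to $F(y)$ and whose differential is the orthogonal polar factor of $dF_y$. This is equivariant and depends smoothly on the $1$-jet of $F$. By Lemma 2(b),(c), for $x\in U$ it is defined on $B(x,2)$ and satisfies
$$|(g^0_y)^{-1}g^0_{y'}|_x\le C\varepsilon\,d(y,y')\qquad(y,y'\in B(x,2)). \tag{7}$$

*Step 2: a Gauss map.* Let $K$ be a hole and put $\Omega=S\setminus\partial_\infty K$. For $\xi\in\Omega$, let $\pi\xi\in\partial K\subset U$ be the point of $K$ that minimizes the Busemann function of $\xi$. Then
$$\tanh d(\pi\xi,\pi\xi')\le d_{\pi\xi}(\xi,\xi'). \tag{8}$$
To see this, let $e$ be the unit vector at $x=\pi\xi$ pointing to $x'=\pi\xi'$. Convexity gives $\langle v_x(\xi),e\rangle\le0$. It also puts $\xi'$ on the far side of the hyperplane through $x'$ orthogonal to $[x,x']$. Hence $\langle v_x(\xi'),e\rangle\ge\tanh d(x,x')$, and (8) follows.

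Define $f:\Omega\to S$ by $f(\xi)=g^0_{\pi\xi}\,\xi$. By (7) and (8), $f$ is locally Lipschitz. At a point $\xi$ of differentiability, with $x=\pi\xi$ held fixed, the differential of $(g^0_x)^{-1}f$ is $I+O(\varepsilon)$. The orientation character of $g^0_{\pi\xi}$ is constant on the connected set $\Omega$. So, up to a reflection, $f$ is a nonconstant $(1+C\varepsilon)$-quasiregular map.

*Step 3: a field on $\widetilde W$.* For $y\in K\cap\widetilde W$ put
$$\Omega_y=\{\xi: d_y(\xi,\partial_\infty K)\ge1/4\}.$$
Seen from $y$, the set $\partial_\infty K$ lies in a closed hemisphere. The set $\Omega_y$ is the complement of one cap or of two small caps, so it is connected.

Cover $\Omega_y$ by at most $C$ balls of radius $1/16$ centered in it. Since $\dim S\ge3$, we may apply (Q4) on the concentric balls of radius $1/8$. Comparing overlapping balls by (M2), we obtain $g_y\in G$ with
$$d_y(g_y^{-1}f\xi,\xi)\le C\varepsilon\quad\text{for all }\xi\in\Omega_y .$$
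Since $\Gamma$ acts freely on $\mathbb H$, we can choose the $g_y$ equivariantly.

Choose $\xi_0$ with $d_y(\xi_0,\partial_\infty K)\ge\sqrt2$, and let $B$ be the $d_y$-ball of radius $1/2$ about $\xi_0$. If $y'\in K\cap\widetilde W$ and $d(y,y')\le1$, then $B\subset\Omega_y\cap\Omega_{y'}$ by (1). So (M2) gives $|g_y^{-1}g_{y'}|_y\le C\varepsilon$.

If $y\in\partial K$, we can take $\xi_0$ to be the endpoint of an outer normal ray, so that $\pi\xi_0=y$. By (8), $\pi(B)\subset B(y,1)$. Then (7) and (M2) give $|g_y^{-1}g_y^0|_y\le C\varepsilon$.

Put $g_y=g^0_y$ outside the holes. A segment of length at most $1$ in $\widetilde W$ meets at most one hole, and meets it in a subsegment. By the triangle inequality we have a $C\varepsilon$-field on $\widetilde W$.

*Step 4: the half-spaces $P^-$.* We first make the field Lipschitz on the hyperplanes $P$. We may assume it is Borel there. To arrange this, precompose it with an equivariant Borel self-map of $\bigcup P$ that has countable image and moves points by at most $1$.

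Regard $G$ as a group of Lorentz matrices, and let $*$ denote the Lorentz adjoint. Fix a smooth radial bump function $\kappa$ on $\mathbb H^m$, of mass $1$ and radius $1$. For $x\in P$ set
$$A_x=\int_P\kappa(d(x,z))\,g_z\,dz,\qquad \hat g_x=A_x(A_x^*A_x)^{-1/2}.$$
By (M1), near any $x_0\in P$ we have $g_{x_0}^{-1}A_x=I+O(\varepsilon)$ in $C^1$. So the inverse square root is defined by its power series, and $\hat g_x\in G$. The construction is equivariant, and for $d(x,x')\le1$,
$$|g_x^{-1}\hat g_x|_x\le C\varepsilon,\qquad|\hat g_x^{-1}\hat g_{x'}|_x\le C\varepsilon\,d(x,x').$$

For $y$ in the interior of $P^-$, let $\bar y$ be its orthogonal projection to $P$, and put $g_y=\hat g_{\bar y}$. If $y,y'\in P^-$ and $d(y,y')\le1$, then $d(\bar y,\bar y')\le Ce^{-d(y,P)}$. Therefore
$$|\hat g_{\bar y}^{-1}\hat g_{\bar y'}|_y\le e^{d(y,P)}\,C\varepsilon\,d(\bar y,\bar y')\le C\varepsilon .$$
This gives a $C\varepsilon$-field on all of $\mathbb H$. ∎

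**Proposition 8.** *Let $(g_x)$ be an $\varepsilon$-field on $\mathbb H$ with $0<\varepsilon\le c$. There is a $\rho$-equivariant homeomorphism $\phi$ of $S$ with*
$$d_x(g_x^{-1}\phi\xi,\xi)\le2\varepsilon\quad\text{for all }x\in\mathbb H,\ \xi\in S. \tag{9}$$
*The pair $(\phi,\phi^{-1})$ has size at most $C\varepsilon^2$.*

*Proof.* Fix $x$ and $\xi$. Let $T$ be the unit translation along the geodesic from $x$ toward $\xi$, and put $x_j=T^jx$. Write $g_{x_j}^{-1}g_{x_{j+1}}=T^je_jT^{-j}$, so that $|e_j|_x\le\varepsilon$. Then
$$g_{x_j}T^j=g_x(e_0T)(e_1T)\cdots(e_{j-1}T).$$
Let $B_r$ be the closed $d_x$-ball of radius $r$ about $\xi$. The map $T$ fixes $\xi$ and has derivative $\exp(-1)$ there. So for small $\varepsilon$, each $e_jT$ maps both $B_{2\varepsilon}$ and $B_{3\varepsilon}$ into themselves, with Lipschitz constant at most $1/2$.

The sets $g_{x_j}T^jB_{3\varepsilon}$ therefore decrease to a single point,
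$$\phi(\xi)=\lim_j g_{x_j}\xi\in g_xB_{2\varepsilon}.$$
If $d(y,x_j)\le1$, then $g_y\xi\in g_{x_j}T^jB_\varepsilon$. Since all rays to $\xi$ are asymptotic, $\phi(\xi)$ does not depend on $x$. This proves (9) and equivariance.

By (9) at $x_j$, the map $\phi$ sends the neighborhood $T^jB_\varepsilon$ of $\xi$ into $g_{x_j}T^jB_{3\varepsilon}$. Hence $\phi$ is continuous. Applying (9) at a point of the geodesic joining two given ideal points shows that $\phi$ is injective. By invariance of domain, $\phi$ is a homeomorphism.

By (9), $g_x$ $2\varepsilon$-approximates $\phi$ at $x$, and $g_x^{-1}$ $2\varepsilon$-approximates $\phi^{-1}$ at $g_xx$. Lemma 2(c) and (3) give $\delta\le C\varepsilon^2$ everywhere. Lemma 2(c) also shows that $H=(F'g_x)(g_x^{-1}F)$ is everywhere $C\varepsilon$-close to the identity in $C^1$.

Thus $H|_M$ lifts to a map $(f,u):M\to M\times\mathbb R$ with $|u|+|du|\le C\varepsilon$ and $f^*\mathsf g_M\ge\frac12\mathsf g_M$. The map $f$ is a covering homotopic to the identity, hence a diffeomorphism. The induced metric on $M$ is
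$$\cosh^2u\;f^*\mathsf g_M+du^2\le(1+C\varepsilon^2)f^*\mathsf g_M .$$
So $\mathcal A(0)\le C\varepsilon^2V$. ∎

## 6. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* Suppose there is a pair of size at most $s$, where $0<s\le s_0$. If $C_n$ is large, the hypothesis on $w$ makes $w$ as large, and $e^{-cw}V$ as small, as we wish. Then (6) and Proposition 7 give an $\varepsilon$-field on $\mathbb H$ with $\varepsilon^2=Ce^{-cw}Vs$. Proposition 8 gives a new pair, of size at most
$$Ce^{-cw}Vs\le s/2 .$$

Start with any pair and iterate. We obtain $\rho$-equivariant homeomorphisms $\phi_j$ of $S$. By (9), there are $g_j\in G$ with $g_j^{-1}\phi_j\to\mathrm{id}$ uniformly.

For $\gamma\neq1$, each $\phi_j$ takes the attracting fixed point of $\gamma$ to that of $\rho(\gamma)$. So there are three distinct points of $S$ on which all the $\phi_j$ agree. Since $G$ acts properly on distinct triples, a subsequence of $(g_j)$ converges to some $g\in G$. Along this subsequence $\phi_j\to g$ uniformly. Passing to the limit in $\phi_j\gamma=\rho(\gamma)\phi_j$ gives $\rho(\gamma)=g\gamma g^{-1}$.

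The statement about homotopy equivalences is equivalent because complete hyperbolic manifolds are aspherical. ∎

*Proof of Corollary C.* Write $N=\mathbb H/\Lambda$. Let $P$ be a hyperplane covering $\Sigma$, with stabilizer $\Lambda_\Sigma$. This subgroup is an intersection of finite-index subgroups of $\Lambda$ [Be].

Put $w_0=C_n\log(2+2\operatorname{vol}\Sigma)$. By compactness of $\Sigma$, only finitely many double cosets $\Lambda_\Sigma\gamma\Lambda_\Sigma\ne\Lambda_\Sigma$ satisfy $d(P,\gamma P)<2w_0$. Choose a finite-index subgroup that contains $\Lambda_\Sigma$ and misses all of them.

The hypersurface $\Sigma$ lifts to the corresponding cover. After cutting along this lift, each component has collar width at least $w_0$ and boundary volume at most $2\operatorname{vol}\Sigma$. Theorem B applies. ∎
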